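\documentclass[a4paper,11pt]{article}

\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{observation}{Observation}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\noindent\textbf{Proof:}}{\hspace*{0mm}\hfill\ensuremath{\Box}\medskip}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Approximating Shortest Paths on Weighted Polyhedral Surfaces\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes a $(1+\eps)$-approximate shortest path between two points on an arbitrary polyhedral surface with $n$ faces in $\Oh(n\eps^{-3}\log^4(n/\eps))$ time. The bound does not depend on the genus or on the shapes and sizes of the faces. Without geometric assumptions, the best ratio previously established in subquadratic time was $7+\eps$, for genus zero. If the faces have weights in $[1,W]$, we obtain a $(1+\eps)$-approximation of the distance, and a corresponding path in compressed form, in $\Oh(n\eps^{-4}\log^2(2W)\log^4(nW/\eps))$ time. This covers the planar weighted region problem, for which the earlier bounds that allow arbitrarily thin faces are at least cubic in $n$.

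The algorithm carries the combination of free space axes and grid balls, which Maheshwari, Sack, and Scheffer developed for the integral Fr\'echet distance, over to the edges of a surface. Its second ingredient is an exact, near-linear compression of shortest path distances in systems of interval isometries.
\end{abstract}

\section{Introduction}

Shortest paths on triangulated surfaces are needed in geographic information systems, robot navigation, and geometry processing. Often each face also has a weight that expresses how hard it is to travel through it. The established exact algorithms take quadratic time even without weights, and so much of the research has turned to approximation.

The usual method places Steiner points in the faces or on the edges and moves every crossing of the path to a nearby Steiner point. This is fast when the faces are well shaped. On a general surface, however, a path of length $1$ may cross $\Theta(n)$ nearly parallel edges of length $1$. If an error is charged at every crossing, each of these edges needs about $n/\eps$ points, and the graph has quadratic size.

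In this paper, we show that near-linear time suffices for all surfaces. Where a path runs through such a stack of edges, we do not round its crossings to fixed points. We let them move jointly along the edges, and we remove the edges of the stack one at a time without any further error.

\subsection{Problem Definition}

A \emph{surface} $S$ is a set of at most $n$ non-degenerate triangles in $\mathbb{R}^3$, its \emph{faces}, where $n\ge 2$. Two faces are disjoint or meet in a common vertex or a common edge, and every edge belongs to at most two faces. There is no condition on genus, boundary, or orientability. Every face $T$ has a weight $w(T)\in[1,W]$. The weight $w(e)$ of an edge $e$ is the smallest weight of a face containing~$e$.

We write $|xy|$ for the Euclidean distance of $x$ and $y$. A \emph{path} $\pi$ is a polygonal curve each of whose segments lies in a face. We call the segments \emph{links} and their endpoints \emph{joints}. The \emph{cost} of a link $xy$ is $|xy|$ times the smallest weight of a face containing it, and the cost $|\pi|_w$ is the sum over all links. The \emph{distance} $d(s,t)$ is the infimum of the costs of the paths from $s$ to $t$.

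Given $\eps\in(0,\frac12]$ and two points $s\neq t$ in the same component of $S$, we ask for a path between them of cost at most $(1+\eps)d(s,t)$. After subdividing a constant number of faces, $s$ and $t$ are vertices of $S$. For $W=1$ this is the \emph{geodesic shortest path problem}. If $S$ lies in a plane, it is the \emph{weighted region problem}, in which obstacles are modelled by omitting faces. Running times refer to the real RAM with square roots.

\subsection{Related Work}

For $W=1$, Mitchell, Mount, and Papadimitriou~\cite{mmp} compute exact shortest paths in $\Oh(n^2\log n)$ time, and Chen and Han~\cite{ch} in $\Oh(n^2)$ time. Kapoor~\cite{kapoor} announced an exact $\Oh(n\log^2 n)$ algorithm. Gaps in it were pointed out by Schreiber and Sharir~\cite{ss}, see also the survey~\cite{survey}, and we do not treat that bound as established. Time $\Oh(n\log n)$ is known for convex polytopes~\cite{ss} and for several classes of realistic polyhedra~\cite{schreiber}. Har-Peled's approximate shortest path maps~\cite{hp} take $\Omega(n^2)$ time to build on general polyhedra. Dubois~\cite{dubois} recently showed how to retriangulate a surface intrinsically with a polylogarithmic dependence on its aspect ratio. His bound for the subsequent shortest path computation is still at least quadratic.

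Varadarajan and Agarwal~\cite{va} broke the quadratic bound for nonconvex polyhedra of genus zero. They obtain the ratio $7(1+\eps)$ in $\Oh(n^{5/3}\log^{5/3}n)$ time and the ratio $15(1+\eps)$ in $\Oh(n^{8/5}\log^{8/5}n)$ time. To our knowledge, it has since remained open whether the ratio $1+\eps$ can be reached in subquadratic time, and whether any constant ratio can be reached in near-linear time.

The weighted region problem is due to Mitchell and Papadimitriou~\cite{mp}. Their approximation scheme takes time $n^8$ times a logarithm of the input parameters. Inkulu and Kapoor~\cite{ik} report a bound of $n^5$ times logarithmic factors. Cheng, Na, Vigneron, and Wang~\cite{cnvw} achieve $n^3\log n$ times a polynomial in $W$ and $1/\eps$. Cheng, Jin, and Vigneron~\cite{cjv} need $\Oh(\eps^{-1}(kn+k^4\log(k/\eps))\log^2(nW/\eps))$ time, where $k$ is the least number such that the $k$ smallest angles sum to at least $\pi$. In the worst case $k=\Theta(n)$. Gudmundsson et al.~\cite{ghrw} construct spanners for the different setting of weights $0$, $1$, and $\infty$.

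The Steiner point algorithms of Sun and Reif~\cite{sr} and of Aleksandrov, Maheshwari, and Sack~\cite{ams} are near-linear for well-shaped faces. The latter runs on weighted surfaces in $\Oh(C\,n\eps^{-1/2}\log(n/\eps)\log(1/\eps))$ time. Here $C$ depends on the geometry and is not bounded by any function of $n$. When $C$ is a constant, this bound is better than ours.

Our starting point is the approximation of the integral Fr\'echet distance by Maheshwari, Sack, and Scheffer~\cite{mss}. When two segments are much closer to each other than they are long, a sufficiently fine uniform grid is too large. They therefore treat the \emph{monotone free space axis} of the two segments exactly. They use grids only in \emph{grid balls} at the places where one axis ends and the next begins, with a mesh proportional to the local distance of the curves. We apply this division to the pairs of edges that bound a face. A new difficulty is that a path on a surface passes through many such pairs in a row, so that the axes have to be composed.

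Several other ingredients have predecessors. Geometrically spaced Steiner points go back to Papadimitriou~\cite{papa}. Refraction and critical reflection of shortest paths are analysed in~\cite{mp}, and Mata and Mitchell~\cite{mm} trace a discrete family of refracted rays. Our compression is related to the projection of points onto logarithmically many cut lines by Clarkson, Kapoor, and Vaidya~\cite{ckv}, to contraction hierarchies~\cite{gssd}, and to algorithms that compose interval isometries~\cite{aht,en}. Clipping the input after a crude distance estimate is standard, compare~\cite{va,cnvw}.

\subsection{Contributions}

\begin{itemize}
\item We compute a $(1+\eps)$-approximate geodesic shortest path on any surface in $\Oh(n\eps^{-3}\log^4(n/\eps))$ time (Theorems~\ref{thm:main} and~\ref{thm:explicit}). This answers both of the above questions affirmatively. It improves the ratio and the running time of~\cite{va} and removes the restriction on the genus.

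\item On weighted surfaces, and hence in the weighted region problem, we approximate the distance within $1+\eps$ in $\Oh(n\eps^{-4}\log^2(2W)\log^4(nW/\eps))$ time (Theorem~\ref{thm:main}). Here the path is returned in compressed form; weighted shortest paths can have $\Omega(n^2)$ links~\cite{mp}. In the plane, an explicit path takes $\Oh(n^2/\eps)$ additional time (Theorem~\ref{thm:explicit}).

\item With a polylogarithmic dependence on the spread of the vertices, one graph of near-linear size approximates the distances between all pairs of vertices (Corollary~\ref{cor:sssp}).
\end{itemize}

\section{Preliminaries}

A joint in the interior of a face can be skipped without raising the cost. We thus assume that all joints lie on edges.

Until Subsection~\ref{sec:together}, we assume that all weights belong to $\{(1+\eps)^i : 0\le i<K\}$ and that $W=(1+\eps)^{K-1}$. We also fix numbers $0<\rho\le\ell$, where $\ell$ is an upper bound on the edge lengths and $\rho$ is a lower bound on the distances to be approximated. Set
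\[
L:=\log\frac{nW\ell}{\eps\rho}
\qquad\text{and}\qquad
\delta:=\frac{1}{\ell}\left(\frac{\eps^2\rho}{400\,nW}\right)^2 .
\]
Then $\delta\le\ell$ and $\log(\ell/\delta)=\Oh(L)$.

Let $T=ABC$ be a face with angle $\alpha$ at $A$. For $x\in AB$ and $y\in AC$, put $a=|Ax|$ and $b=|Ay|$. The law of cosines gives
\begin{equation}\label{eq:leash}
|xy|^2=(a-b)^2+4ab\sin^2(\alpha/2).
\end{equation}
In the terminology of~\cite{mss}, the pairs $(a,b)$ form the parameter cell of $AB$ and $AC$. The line $a=b$ is its monotone free space axis, on which $xy$ is perpendicular to the angular bisector. The axis matches the two edges \emph{isometrically}, and the first term of~\eqref{eq:leash} depends only on the offset from the axis. We cut the axis into pieces on which the second term is almost constant.

\begin{definition}\label{def:band}
For a face $T=ABC$ and its corner $A$, let $a_0:=\frac12(|AB|+|AC|-|BC|)$ and $a_j:=a_0(1+\eps)^{-j}$. Let $J\ge 0$ be the least index with $a_J\le\delta$. For $0\le j<J$, the points of $AB$ and of $AC$ whose distance from $A$ lies in $[a_{j+1},a_j]$ form the two \emph{sides} of a \emph{band} $\beta$ of $T$. Its \emph{height} is $h(\beta):=2a_j\sin(\alpha/2)>0$. For a point $x$ on one side, $\beta(x)$ is the point on the other side at the same distance from $A$.

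The \emph{breakpoints} are the vertices of $S$ and, for all faces and corners, the points of $AB$ and $AC$ at the distances $a_0,\dots,a_J$ from $A$.
\end{definition}

The number $a_0$ is the distance from $A$ to the points where the incircle touches $AB$ and $AC$. The values $a_0$ of the corners $A$ and $B$ are positive and sum to $|AB|$. Hence the sides of the bands of one face have pairwise disjoint interiors and contain no vertex of $S$.

\begin{definition}
Let $z$ be a breakpoint on an edge $e$. The \emph{grid ball} of $z$ on $e$ consists of $z$ and the points of $e$ at the distances $\delta(1+\eps)^i$, $i=0,1,2,\dots$, from $z$. A \emph{grid point} is a point of some grid ball.
\end{definition}

\begin{lemma}\label{lem:count}
Every face has $\Oh(L/\eps)$ bands, and every edge carries $\Oh(L^2/\eps^2)$ grid points. The number $Z$ of breakpoints satisfies $14ZW\delta\le\eps\rho$.
\end{lemma}
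\begin{proof}
At every corner, $J\le 1+2\eps^{-1}\ln(\ell/\delta)=\Oh(L/\eps)$. An edge receives breakpoints from at most four corners, and a grid ball has $\Oh(L/\eps)$ points. This proves the first claim. Each of the at most $3n$ corners contributes at most $2(J+1)+1$ breakpoints. Using $\ln x\le\sqrt{x}$, we get
\[
Z\le 15n+12n\eps^{-1}\sqrt{\ell/\delta}\le 27n\eps^{-1}\sqrt{\ell/\delta}.
\]
Therefore $14ZW\delta\le 378\,nW\eps^{-1}\sqrt{\ell\delta}\le\eps\rho$.
\end{proof}

\begin{definition}
A \emph{route} is a path in which every link has been assigned one of the following types. The \emph{price} of the route is the sum of the prices of its links.
\begin{itemize}
\item A \emph{slide} $xy$ lies in an edge $e$. Its price is $w(e)|xy|$.
\item A \emph{grid link} $xy$ joins two grid points of a face $T$. Its price is $w(T)|xy|$.
\item A \emph{band link} $xy$ joins the two sides of a band $\beta$ of a face $T$. Its price is $w(T)\sqrt{u^2+h(\beta)^2}$, where $u$ is the distance between $\beta(x)$ and $y$.
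\end{itemize}
\end{definition}

For a band link, $2\sqrt{ab}\sin(\alpha/2)$ lies between $h(\beta)/(1+\eps)$ and $h(\beta)$. Thus~\eqref{eq:leash} implies:

\begin{observation}\label{obs:price}
The price of a band link $xy$ in $T$ lies between $w(T)|xy|$ and $(1+\eps)w(T)|xy|$.
\end{observation}

\section{An Algorithm for Approximating Weighted Shortest Paths}

We build a directed graph $G$ from two parts $G_1$ and $G_2$ and run Dijkstra's algorithm on it. The part $G_1$ connects grid points of the same face. The part $G_2$ connects grid points across stacks of bands. We speak of \emph{nodes} and \emph{arcs} of graphs, and we write $d_G$ for the distance in $G$.

\medskip
\noindent{\bf Construction of $G_1$:}
We use the following standard fact about $\Theta$-graphs~\cite[Chapter~4]{ns}. For $m$ points in the plane, one can compute in $\Oh(\eps^{-1}m\log m)$ time a straight-line graph on them with $\Oh(m/\eps)$ edges in which all distances are at most $1+\eps$ times the Euclidean distances. We compute this graph for the grid points of every face $T$, multiply its lengths by $w(T)$, and direct its edges both ways. The union over all faces is $G_1$.

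\medskip
For $G_2$ we need an intermediate structure.

\begin{definition}\label{def:system}
A \emph{strip system} consists of finitely many gates, strips, and terminals. A \emph{gate} $g$ is a copy of an edge of $S$, and $w(g)$ is the weight of that edge. Different gates are regarded as disjoint. The \emph{terminals} are points of gates. A \emph{strip} $\sigma$ from a gate $g$ to a gate $g'$ is an isometry from a closed segment $\dom\sigma\subseteq g$ of positive length onto a segment $\im\sigma\subseteq g'$, together with a price $c(\sigma)$. We require:
\begin{itemize}
\item[(S1)] On every gate, the domains have pairwise disjoint interiors, and so do the images.
\item[(S2)] $c(\sigma)\ge\min\{w(g),w(g')\}\cdot|x\,\sigma(x)|$ for all $x\in\dom\sigma$, with the distance measured in $\mathbb{R}^3$.
\end{itemize}
A \emph{walk} is a sequence of consecutive slides and hops. A \emph{slide} leads from a point $x$ to a point $y$ of the same gate $g$ at price $w(g)|xy|$. A \emph{hop} leads from a point $x\in\dom\sigma$ to $\sigma(x)$ at price $c(\sigma)$.
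\end{definition}

\noindent{\bf Construction of the systems $\Sigma_q$:}
Let
\[
Q:=\bigl(\{0,\eps,2\eps,\dots\}\cap[0,1)\bigr)\cup\{(1+\eps)^i: 0\le i<K\}.
\]
We define one strip system $\Sigma_q$ for each $q\in Q$. The number $q$ plays the role of the quantity that is conserved in Snell's law.

Call a face $T$ \emph{usable} if $w(T)>q$. For an edge $f$ of a usable face $T$, let $T^f$ be the other usable face at $f$ if there is one, and let $T^f:=T$ otherwise. These two cases model refraction and reflection. The map $T\mapsto T^f$ is an involution on the usable faces at $f$.

For every usable face $T$, every edge $e$ of $T$, and both orientations $o$ of $e$, there is a gate $(e,T,o)$, which is a copy of $e$. It stands for being on $e$ and about to enter $T$. All copies of grid points are terminals.

The strips leaving $(e,T,o)$ are defined as follows. Let $\beta$ be a band of $T$ with a side $I\subset e$. Let $I'\subset f$ be its other side, and let $o'$ be the orientation of the edge $f$ to which $x\mapsto\beta(x)$ carries $o$. Put
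\[
u':=\frac{h(\beta)\,q}{\sqrt{w(T)^2-q^2}} .
\]
The strip of $\beta$ leads to the gate $(f,T^f,o')$. It maps $x\in I$ to the point at distance $u'$ from $\beta(x)$ in direction $o'$, provided that this point lies in $I'$. Its price is $w(T)\sqrt{u'^2+h(\beta)^2}$, the price of the corresponding band link. We omit the strip unless $u'$ is smaller than the length of~$I$.

Condition (S2) follows from Observation~\ref{obs:price}. For (S1), the strips leaving a gate come from different bands of one face. A strip arriving at $(f,T',o')$ comes from a band of the face $(T')^f$, and each such band yields at most one of them because $o'$ determines $o$. As the sides of the bands of a face have disjoint interiors, (S1) holds. By Lemma~\ref{lem:count}, the system $\Sigma_q$ has at most $6n$ gates and $\Oh(nL^2/\eps^2)$ strips and terminals.

\medskip
\noindent{\bf Construction of $G_2$:}
We turn a strip system $\Sigma$ into a directed graph $H(\Sigma)$ by eliminating its gates. A point of a gate can be marked as an \emph{entry}, as an \emph{exit}, or as both, which counts as two marks. The nodes of $H(\Sigma)$ are the points that ever receive a mark.

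Initially all gates are \emph{live} and there are no arcs. The terminals and the endpoints of images are entries. The terminals and the endpoints of domains are exits. As long as there is a live gate, we consider the live gates of maximum weight, choose among them a gate $g$ with the fewest marks, and eliminate it:
\begin{enumerate}
\item[(1)] Discard all strips from $g$ to $g$.
\item[(2)] Join any two consecutive marked points $x,y$ of $g$ by arcs of length $w(g)|xy|$ in both directions.
\item[(3)] For every strip $\tau$ leaving $g$ and every $x\in\dom\tau$ that is an entry or an endpoint of $\dom\tau$, add the arc $(x,\tau(x))$ of length $c(\tau)$ and mark $\tau(x)$ as an entry.
\item[(4)] For every strip $\sigma$ arriving at $g$ and every $x\in\im\sigma$ that is an exit or an endpoint of $\im\sigma$, add the arc $(\sigma^{-1}(x),x)$ of length $c(\sigma)$ and mark $\sigma^{-1}(x)$ as an exit.
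\item[(5)] For every $\sigma$ arriving at $g$ and every $\tau$ leaving $g$ such that $\im\sigma\cap\dom\tau$ has positive length, add the strip $\tau\circ\sigma$ with domain $\sigma^{-1}(\im\sigma\cap\dom\tau)$ and price $c(\sigma)+c(\tau)$.
\item[(6)] Discard all strips arriving at or leaving $g$, and declare $g$ \emph{dead}.
\end{enumerate}

The graph $G_2$ is the disjoint union of the graphs $H(\Sigma_q)$ for $q\in Q$. We obtain $G$ from $G_1$ and $G_2$ by joining every terminal to the grid point of which it is a copy, using arcs of length zero in both directions.

\medskip
\noindent{\bf Analysis of the approach:}
We keep a record of all strips ever created, and every strip from Step~(5) points to its two factors. A hop along such a strip unfolds into hops of the original system with the same total price. By Observation~\ref{obs:price}, every arc of $G$ therefore stands for a path on $S$ whose cost is at most the length of the arc. In particular, $d(s,t)\le d_G(s,t)$. We call a path in $G$, together with these records, a \emph{compressed path}.

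For the upper bound, we first show that the elimination loses nothing and is fast (Subsection~\ref{sec:elim}). Next, we turn an arbitrary path into a route and separate this route into pieces of two kinds (Subsection~\ref{sec:sep}):

\smallskip
\noindent{\bf Case A:} The piece is a grid link. By construction, $G_1$ joins its ends with length at most $1+\eps$ times its price.

\noindent{\bf Case B:} The piece is a locally optimal sequence of band links and slides. Then one of the systems $\Sigma_q$ contains a walk with at most $1+\eps$ times its price (Subsection~\ref{sec:caseB}).

\subsection{Analysis of the elimination}\label{sec:elim}

Throughout this subsection, $\Sigma$ is an arbitrary strip system.

\begin{lemma}\label{lem:inv}
Before and after every elimination, the following hold.
\begin{itemize}
\item[(a)] The current strips connect live gates and satisfy (S1) and (S2).
\item[(b)] On live gates, all terminals, heads of arcs, and endpoints of images are entries, and all terminals, tails of arcs, and endpoints of domains are exits.
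\item[(c)] Every arc has an end on a dead gate.
\end{itemize}
\end{lemma}
\begin{proof}
The claims hold initially. Consider the elimination of $g$.

For a fixed $\sigma$, the domains of the strips $\tau\circ\sigma$ lie in $\dom\sigma$. They have disjoint interiors because the domains of the strips $\tau$ do. Since $\sigma$ is discarded, the domains satisfy (S1) again, and the argument for images is symmetric. Let $\sigma$ start at $g'$ and let $\tau$ end at $g''$. As $g$ is a heaviest live gate, (S2) gives, for $x\in\dom(\tau\circ\sigma)$, $y=\sigma(x)$, and $z=\tau(y)$,
\[
c(\sigma)+c(\tau)\ge w(g')|xy|+w(g'')|yz|\ge\min\{w(g'),w(g'')\}\,|xz| .
\]
This proves (a).

Every new arc has an end on $g$, which proves (c). An end that does not lie on $g$ receives the required mark in Step~(3) or~(4). Finally, let $y$ be an endpoint of a segment $\im\sigma\cap\dom\tau$ from Step~(5). Then $y$ is an endpoint of $\im\sigma$, and so an entry, or it is an endpoint of $\dom\tau$, and so an exit. In both cases, Step~(3) marks $\tau(y)$ as an entry and Step~(4) marks $\sigma^{-1}(y)$ as an exit. This proves (b).
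\end{proof}

The next lemma rests on the fact that strips are isometries of constant price. A slide on the heaviest gate can be moved through a strip to a neighbouring gate, where it is no more expensive.

\begin{lemma}\label{lem:exact}
If $\Sigma$ has a walk of price $c$ from one terminal to another, then $H(\Sigma)$ has a path of length at most $c$ from the first to the second.
\end{lemma}
\begin{proof}
At any stage, a \emph{mixed walk} may use slides on live gates, hops along current strips, and the arcs added so far, the price of an arc being its length. We show that every elimination preserves the existence of a mixed walk of price at most $c$ between the two terminals. At the end, such a mixed walk consists of arcs only.

Consider the elimination of $g$. By (S2), a hop from $g$ to $g$ can be replaced by a slide. By Lemma~\ref{lem:inv}(c), no arc has both ends on $g$. After merging consecutive slides, every visit of the mixed walk to $g$ is thus a single slide from a point $x$ to a point $x'$, possibly of length zero. By Lemma~\ref{lem:inv}(b), the point $x$ is an entry unless it is reached by a hop along some strip $\sigma$. Likewise, $x'$ is an exit unless it is left by a hop along some strip $\tau$. The other gates of $\sigma$ and $\tau$ differ from $g$ and have weight at most $w(g)$. No hop is adjacent to two visits, so we can treat the visits independently.

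\begin{itemize}
\item \emph{Neither hop is present.} Both $x$ and $x'$ are marked, and we use the arcs from Step~(2).

\item \emph{Only $\tau$ is present.} Let $y$ be the point of $\dom\tau$ closest to $x$. It lies between $x$ and $x'$, and it is either the entry $x$ or an endpoint of $\dom\tau$. We go from $x$ to $y$ on arcs from Step~(2), take the arc $(y,\tau(y))$, and slide to $\tau(x')$. The price is at most $w(g)|xy|+c(\tau)+w(g)|yx'|$, which is the old price.

\item \emph{Only $\sigma$ is present.} This is symmetric to the previous case, with Step~(4) in place of Step~(3).

\item \emph{Both are present, and $\im\sigma\cap\dom\tau$ has positive length.} The segments $\im\sigma$, $\dom\tau$, and $xx'$ lie on a line and intersect pairwise, so they have a common point $y$. We slide from $\sigma^{-1}(x)$ to $\sigma^{-1}(y)$, hop along $\tau\circ\sigma$, and slide from $\tau(y)$ to $\tau(x')$.

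\item \emph{Both are present, and $\im\sigma\cap\dom\tau$ has at most one point.} Let $y\in\im\sigma$ and $y'\in\dom\tau$ be the closest pair of points. They are endpoints of their segments, and $x,y,y',x'$ lie on $g$ in this order. We slide from $\sigma^{-1}(x)$ to $\sigma^{-1}(y)$, follow arcs via $y$ and $y'$ to $\tau(y')$, and slide to $\tau(x')$.
\end{itemize}
In the last two cases we pay $c(\sigma)+c(\tau)$ and cover a total length of $|xx'|$ on gates of weight at most $w(g)$. Hence the price does not increase in any case. The new mixed walk uses neither slides on $g$ nor discarded strips.
\end{proof}

\begin{lemma}\label{lem:size}
Let $\Sigma$ have at most $m$ gates with at most $K$ different weights, and at most $N$ strips and terminals in total, where $N\ge m\ge 2$. Then the construction of $H(\Sigma)$ creates $\Oh(NK\log m)$ nodes, arcs, and strips and takes $\Oh(NK\log m\log N)$ time.
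\end{lemma}
\begin{proof}
We claim that the live gates always carry at most $4N$ marks in total. This holds initially. If $x$ is an endpoint of $\dom\tau$ in Step~(3), then $\tau(x)$ is already an entry by Lemma~\ref{lem:inv}(b). By (S1), a point lies in the interior of at most one domain. Thus every entry of $g$ gives rise to at most one new entry. Symmetrically, every exit of $g$ gives rise to at most one new exit. Since the marks of $g$ no longer count after Step~(6), the claim follows.

Let $\mu(g)$ be the number of marks of $g$ when it is eliminated, and fix a direction on $g$. By (S1), the strips leaving $g$ have domains with different first endpoints, and these are exits. The same holds for arriving strips, images, and entries. So at most $\mu(g)$ strips are incident to $g$. By (S1) again, every point lies in at most two domains and two images, and the overlay of domains and images in Step~(5) has $\Oh(\mu(g))$ segments. The elimination therefore creates $\Oh(\mu(g))$ objects. We keep the marks and strips of each gate in balanced search trees, and the live gates in a heap ordered by weight and number of marks. Then the elimination takes $\Oh((1+\mu(g))\log N)$ time.

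If $j$ live gates have maximum weight when $g$ is chosen, then $\mu(g)\le 4N/j$. Summing over the gates of one weight gives at most $4N(1+\frac12+\dots+\frac1m)$. Hence $\sum_g\mu(g)=\Oh(NK\log m)$.
\end{proof}

\subsection{Separation of a path}\label{sec:sep}

We begin by showing that a link that is not captured by a band is captured by the grid balls.

\begin{lemma}\label{lem:link}
Let $x$ and $y$ lie on the boundary of a face $T$, but not on a common edge. Then $xy$ joins the two sides of a band of $T$, or each of $x$ and $y$ lies on an edge of $T$ that has a breakpoint within distance $\max\{\delta,|xy|\}$ of it.
\end{lemma}
\begin{proof}
Name the vertices of $T$ such that $x\in AB$ and $y\in AC$, and use the notation of~\eqref{eq:leash} and Definition~\ref{def:band}. By symmetry, let $a\le b$.

Suppose that $a\ge a_0$. The triangle inequality $|BC|\le(|AB|-a)+|xy|+(|AC|-b)$ gives $(a-a_0)+(b-a_0)\le|xy|$, so the two breakpoints at distance $a_0$ from $A$ will do. If some $a_j$ with $0\le j\le J$ lies in $[a,b]$, we take the two breakpoints at distance $a_j$, because $b-a\le|xy|$. If $b<a_J$, both points are within $\delta$ of $A$. Otherwise, $a_{j+1}<a\le b<a_j$ for some $j<J$, and $xy$ joins the sides of a band.
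\end{proof}

Moving a joint to a grid point can cause an additive error of order $W\delta$. We charge these errors to breakpoints, so that no bound on the number of links is needed.

\begin{lemma}\label{lem:route}
For every path $\pi$ between two vertices of $S$, there is a route between them of price at most $(1+4\eps)|\pi|_w+\eps\rho$. It has at most as many band links as $\pi$ has links.
\end{lemma}
\begin{proof}
A joint $x$ is \emph{near} a breakpoint $z$ if both lie on a common edge and $|xz|\le\delta$. We scan the joints of $\pi$ in order. When we meet a joint $x$ that is near some breakpoint $z$, let $x'$ be the last joint of $\pi$ near $z$. We replace the subpath from $x$ to $x'$ by the slides $xz$ and $zx'$ and resume the scan after $x'$. Every breakpoint is used at most once. Thus the new slides have total price at most $2ZW\delta$, and at most $3Z$ joints of the resulting path are near a breakpoint.

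Now consider a remaining link $xy$ of $\pi$. If it lies in an edge, it is a slide whose price equals its cost. Otherwise, it lies in a unique face $T$ and has cost $w(T)|xy|$. If it joins the sides of a band, we make it a band link and apply Observation~\ref{obs:price}.

If it does not, let $z$ be the breakpoint that Lemma~\ref{lem:link} provides for $x$. If $|xz|\le\delta$, then $x$ is near $z$, and we put $\hat x:=z$. Otherwise $\delta<|xz|\le|xy|$, and the grid ball of $z$ has a point $\hat x$ between $z$ and $x$ with $|x\hat x|\le\eps|xy|$. Define $\hat y$ in the same way. We replace $xy$ by the slide $x\hat x$, the grid link $\hat x\hat y$, and the slide $\hat yy$. Their price is at most
\[
w(T)\bigl(|xy|+2|x\hat x|+2|y\hat y|\bigr).
\]
This is at most $(1+4\eps)w(T)|xy|$, plus $2W\delta$ for each of $x$ and $y$ that is near a breakpoint.

Every joint belongs to at most two links. Hence all additive terms sum to at most $2ZW\delta+12ZW\delta$, which is at most $\eps\rho$ by Lemma~\ref{lem:count}.
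\end{proof}

\begin{definition}\label{def:taut}
A \emph{chain} is a route with joints $y_0,x_1,y_1,\dots,x_k,y_k,x_{k+1}$, where $k\ge1$, of the following form. The ends $y_0$ and $x_{k+1}$ are grid points. For $1\le i\le k$, the link $x_iy_i$ is a band link of a band $\beta_i$ in a face $T_i$ and leads from an edge $e_{i-1}$ to an edge $e_i$. For $0\le i\le k$, the link $y_ix_{i+1}$ is a slide on $e_i$, possibly of length zero. The chain is \emph{taut} if:
\begin{itemize}
\item[(T1)] Its price cannot be lowered by moving $x_1,y_1,\dots,x_k,y_k$ within the respective sides of their bands.
\item[(T2)] No slide $y_ix_{i+1}$ with $1\le i<k$ contains a grid point, and no band link joins two grid points.
\item[(T3)] If $T_i=T_{i+1}$, then $y_i\ne x_{i+1}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:sep}
Every route between two grid points can be replaced by a concatenation of grid links and taut chains with the same ends, without increasing the price or the number of band links.
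\end{lemma}
\begin{proof}
We use induction on the number of band links. Cut the route at all joints that are grid points. Every grid link becomes a piece of its own. An inner joint of any other piece is not a vertex of $S$ and so lies on a unique edge. We can therefore merge consecutive slides. A piece without band links becomes one slide between grid points. This is a grid link of the same price in a lightest face at that edge. Every remaining piece is a chain after slides of length zero have been inserted.

Consider such a chain. Its price is a continuous function of $x_1,y_1,\dots,x_k,y_k$ on a product of closed segments. We pass to a minimizer, which satisfies (T1). If (T2) or (T3) fails, we reduce the chain to routes with fewer band links, to which the induction hypothesis applies:
\begin{itemize}
\item If a slide $y_ix_{i+1}$ with $1\le i<k$ contains a grid point, we cut the chain there. Both parts have fewer than $k$ band links.
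\item If a band link joins two grid points, we declare it a grid link. By Observation~\ref{obs:price}, its price does not increase.
\item Let (T2) hold, and let $T_i=T_{i+1}$ and $y_i=x_{i+1}$. This point is not a breakpoint, so it is interior to a side of $\beta_i$ and to a side of $\beta_{i+1}$. Hence $\beta_i=\beta_{i+1}$, and both $x_i$ and $y_{i+1}$ lie on $e_{i-1}$. We replace the part between them by the slide $x_iy_{i+1}$. Its price is at most $w(T_i)(|x_iy_i|+|x_{i+1}y_{i+1}|)$, and thus at most the price of the two band links.
\end{itemize}
This completes the induction.
\end{proof}

\subsection{Analysis of Case B}\label{sec:caseB}

Fix a taut chain with the notation of Definition~\ref{def:taut}, and abbreviate $w_i:=w(T_i)$ and $h_i:=h(\beta_i)$. Choose an orientation $o_0$ of $e_0$, and let $o_i$ be the orientation of $e_i$ to which $x\mapsto\beta_i(x)$ carries $o_{i-1}$. An edge that occurs several times may be oriented differently at each occurrence. Let $u_i$ be the signed distance from $\beta_i(x_i)$ to $y_i$ with respect to $o_i$, and put $\lambda_i:=\sqrt{u_i^2+h_i^2}$. The $i$-th band link has price $w_i\lambda_i$.

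The following form of Snell's law holds with a single constant along the whole chain.

\begin{lemma}\label{lem:snell}
For a suitable choice of $o_0$, there is a $p\ge0$ such that $w_iu_i=p\lambda_i$ and $p<w_i$ for $1\le i\le k$. Moreover, $T_i=T_{i+1}$ implies $p=w(e_i)$.
\end{lemma}
\begin{proof}
Let $p_i:=w_iu_i/\lambda_i$. This is the derivative of $w_i\lambda_i$ with respect to $u_i$, and $|p_i|<w_i$ because $h_i>0$.

Let $1\le i<k$. By (T2), the points $y_i$ and $x_{i+1}$ are interior to the sides of their bands. Move both by the same small amount $\xi$, of either sign, along $o_i$. Then $u_i$ changes by $\xi$ and $u_{i+1}$ by $-\xi$, while all slides keep their lengths. By (T1), we get $p_i=p_{i+1}$. So all $p_i$ have a common value $p$. Reversing $o_0$ changes the sign of $p$, and we may assume $p\ge0$.

If $T_i=T_{i+1}$, the slide $y_ix_{i+1}$ has positive length by (T3). When we move $y_i$ alone, the price has derivative $p+w(e_i)$ or $p-w(e_i)$. This derivative vanishes by (T1), and so $p=w(e_i)$.
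\end{proof}

We now round $p$ down to $Q$. After each hop we slide back to the chain, so that the rounding cannot divert the walk into other bands.

\begin{lemma}\label{lem:walk}
If the taut chain has price $c$, then some $\Sigma_q$ has a walk with $k$ hops and price at most $(1+\eps)c$ from a copy of $y_0$ to a copy of $x_{k+1}$.
\end{lemma}
\begin{proof}
Let $q$ be the largest element of $Q$ with $q\le p$. Since $q\le p<w_i$, all faces $T_i$ are usable in $\Sigma_q$. The definition of $Q$ gives
\begin{equation}\label{eq:pq}
p-q\le\eps\max\{1,q\}\le\eps w_i \qquad\text{for } 1\le i\le k.
\end{equation}

We claim that $T_i^{e_i}=T_{i+1}$ for $1\le i<k$. If $T_i\ne T_{i+1}$, this holds because both faces are usable. If $T_i=T_{i+1}$, then $p=w(e_i)\in Q$ by Lemma~\ref{lem:snell}, and so $q=w(e_i)$. The face that determines the weight of $e_i$ is then not usable. Hence $T_i$ is the only usable face at $e_i$, and the claim follows.

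Put $T_{k+1}:=T_k^{e_k}$ and $g_i:=(e_i,T_{i+1},o_i)$ for $0\le i\le k$. By Lemma~\ref{lem:snell},
\[
0\le u_i':=\frac{h_i\,q}{\sqrt{w_i^2-q^2}}\le\frac{h_i\,p}{\sqrt{w_i^2-p^2}}=u_i .
\]
By (T2), the points $x_i$ and $y_i$ are not both endpoints of sides of $\beta_i$. So $u_i$, and with it $u_i'$, is smaller than the length of these sides. Thus $\beta_i$ defines a strip from $g_{i-1}$ to $g_i$. Its domain contains $x_i$, and it maps $x_i$ to a point between $\beta_i(x_i)$ and $y_i$.

The walk performs every slide $y_ix_{i+1}$ on $g_i$, at the same price as the chain. In place of the band link $x_iy_i$, it hops along the strip of $\beta_i$ and then slides the distance $u_i-u_i'$ to $y_i$. Put $\lambda_i':=\sqrt{u_i'^2+h_i^2}$. Then $w_iu_i'=q\lambda_i'$ and $\lambda_i'\le\lambda_i$. As $w(e_i)\le w_i$, the hop and the slide together have price at most
\[
w_i\lambda_i'+w_i(u_i-u_i')
=(w_i-q)\lambda_i'+p\lambda_i
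\le(w_i+p-q)\lambda_i
\stackrel{\eqref{eq:pq}}{\le}(1+\eps)w_i\lambda_i .
\]
Summing over $i$ proves the lemma.
\end{proof}

Given a path between two vertices, we apply Lemmas~\ref{lem:route} and~\ref{lem:sep} to it. Every grid link is approximated within $1+\eps$ in $G_1$. Every taut chain is approximated within $1+\eps$ in $G_2$, by Lemmas~\ref{lem:walk} and~\ref{lem:exact}. The arcs of length zero join these pieces, and we obtain:

\begin{corollary}\label{cor:upper}
For every path $\pi$ between two vertices $s$ and $t$ of $S$,
\[
d_G(s,t)\le(1+\eps)\bigl((1+4\eps)|\pi|_w+\eps\rho\bigr).
\]
\end{corollary}

\subsection{Putting the pieces together}\label{sec:together}

We return to arbitrary weights in $[1,W]$.

\begin{theorem}\label{thm:graph}
Let $0<\rho\le\ell$, and let $S$ have no edge longer than $\ell$. Put
\[
L=\log\frac{nW\ell}{\eps\rho},\qquad K=1+\lceil\log_{1+\eps}W\rceil,\qquad M=n\,\eps^{-2}K(K+\eps^{-1})L^3 .
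\]
In $\Oh(ML)$ time, we can compute a directed graph $G$ of size $\Oh(M)$ whose nodes include the vertices of $S$, such that
\[
d(s,t)\le d_G(s,t)\le(1+\eps)\,d(s,t)
\]
for all vertices $s,t$ with $d(s,t)\ge\rho$. Every path in $G$ is a compressed path on $S$ whose cost is at most its length in $G$.
\end{theorem}
\begin{proof}
Round every weight up to the nearest power of $1+\eps$ and construct $G$ for the rounded weights. Costs do not decrease, and they grow by a factor of at most $1+\eps$. So the lower bound and the claim on compressed paths hold for the original weights as well. Taking the infimum over $\pi$ in Corollary~\ref{cor:upper} and using $\rho\le d(s,t)$, we get
\[
d_G(s,t)\le(1+\eps)^2(1+5\eps)\,d(s,t)\le(1+14\eps)\,d(s,t).
\]
We run the construction with $\eps/14$ in place of $\eps$, which changes $K$, $L$, and $M$ by constant factors.

By Lemma~\ref{lem:count}, the graph $G_1$ has size $\Oh(nL^2/\eps^3)$ and is built in $\Oh(nL^3/\eps^3)$ time. There are $\Oh(K+\eps^{-1})$ systems $\Sigma_q$. To each of them, Lemma~\ref{lem:size} applies with $m=6n$ and $N=\Oh(nL^2/\eps^2)$. Since $\log m$ and $\log N$ are $\Oh(L)$, the bounds follow.
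\end{proof}

For a single pair of points, the dependence on $\ell/\rho$ can be removed.

\begin{lemma}\label{lem:clip}
In $\Oh(n\log n)$ time, we can compute a number $r$ with $0<r\le d(s,t)$ and a surface $S'$ contained in $S$ with at most $7n$ faces and no edge longer than $11nWr$. The distance from $s$ to $t$ is the same on both surfaces, and every path on $S'$ is a path of no greater cost on $S$.
\end{lemma}
\begin{proof}
Consider the graph in which every face is adjacent to its three edges and its three vertices. Give every face, edge, and vertex its Euclidean distance from $s$ as a value. Let $r$ be the least number such that $s$ and $t$ are connected in the subgraph on the nodes of value at most $r$. We find it by sorting and a union-find structure. Note that $r\ge|st|>0$.

The faces, edges, and vertices met by a path from $s$ to $t$ connect $s$ to $t$ in this graph. The path therefore has a point at distance at least $r$ from $s$, and so $d(s,t)\ge r$. Conversely, take a simple path from $s$ to $t$ in the subgraph, and choose on each of the edges and vertices of $S$ along it a point within distance $r$ of $s$. Consecutive points lie in a common face. This gives a path with at most $n$ links of length at most $2r$, and so $d(s,t)\le 2nWr$.

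Let $C$ be a cube with centre $s$ and side length $6nWr$. Discard the faces that miss the interior of $C$. Every other face meets $C$ in a convex polygon with at most nine vertices. We cut this polygon by diagonals into at most seven triangles, which inherit its weight. Two of the polygons are disjoint or share a vertex or an edge, so the result is a surface $S'$. Its edges have length at most $6\sqrt3\,nWr\le 11nWr$. A path on $S'$ costs no more on $S$. A path on $S$ that starts at $s$ and has cost less than $3nWr$ stays in the interior of $C$. After subdividing its links at the diagonals, it is a path of the same cost on $S'$.
\end{proof}

We apply Theorem~\ref{thm:graph} to $S'$ with $\rho=r$ and $\ell=11nWr$. Then $L=\Oh(\log(nW/\eps))$, and Dijkstra's algorithm takes $\Oh(M\log M)=\Oh(ML)$ time. We have $K=\Oh(\eps^{-1}\log(2W))$ in general and $K=1$ for $W=1$. This proves the main theorem.

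\begin{theorem}\label{thm:main}
Let $s$ and $t$ be two points on a surface with $n$ faces and weights in $[1,W]$. A number $D$ with $d(s,t)\le D\le(1+\eps)d(s,t)$, and a compressed path from $s$ to $t$ of cost at most $D$, can be computed deterministically in time
\[
\Oh\!\left(\frac{n}{\eps^4}\,\log^2(2W)\,\log^4\frac{nW}{\eps}\right).
\]
For $W=1$, the time is $\Oh\!\left(n\eps^{-3}\log^4(n/\eps)\right)$.
\end{theorem}

\section{Explicit paths and single-source distances}

Theorem~\ref{thm:main} does not bound the number of links into which the compressed path unfolds. We can control this number by charging a small fee for every hop.

\begin{theorem}\label{thm:explicit}
Suppose that we are given a number $\Lambda$ such that some shortest path from $s$ to $t$ has at most $\Lambda$ links. Then the links of a path of cost at most $(1+\eps)d(s,t)$ can be listed within the time of Theorem~\ref{thm:main} plus $\Oh(\Lambda/\eps)$.
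\end{theorem}
\begin{proof}
Compute $D$ by Theorem~\ref{thm:main} and put $\eta:=\eps D/(7\Lambda)$. Repeat the construction on $S'$, but add $\eta$ to the price of every strip of every $\Sigma_q$ before the elimination starts. Conditions (S1) and (S2) remain true, so Lemmas~\ref{lem:exact} and~\ref{lem:size} still apply.

The given shortest path has at most $7\Lambda$ links on $S'$. By Lemmas~\ref{lem:route}, \ref{lem:sep}, and~\ref{lem:walk}, the walks that we derive from it have at most $7\Lambda$ hops in total. The fees therefore add at most $\eps D$ to the bound of Corollary~\ref{cor:upper}. Hence a shortest path from $s$ to $t$ in the new graph has length at most $(1+\Oh(\eps))d(s,t)$, and this also bounds the cost of the path on $S$ that it represents.

Every original hop contributes at least $\eta$ to this length, so the path unfolds into $\Oh(\Lambda/\eps)$ original hops. Unfolding a strip is a traversal of the binary tree of its factors and takes time linear in the number of hops produced. Each of the other $\Oh(M)$ arcs yields at most one link. Rescaling $\eps$ by a constant completes the proof.
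\end{proof}

For $W=1$, a shortest path meets every face in at most one segment, and we can take $\Lambda=n$. The explicit path is then found in $\Oh(n\eps^{-3}\log^4(n/\eps))$ time. In a weighted planar subdivision, there is a shortest path with $\Oh(n^2)$ links~\cite{mp}, so the additional time is $\Oh(n^2/\eps)$.

The graph of Theorem~\ref{thm:graph} does not depend on a source. Let $\rho$ and $\ell$ be the smallest and the largest Euclidean distance between two vertices of $S$, or estimates within a constant factor from below and from above, respectively. Such values can be computed in $\Oh(n\log n)$ time. The ratio $\Delta$ of the largest to the smallest distance is the \emph{spread} of the vertices.

\begin{corollary}\label{cor:sssp}
In $\Oh(n\eps^{-4}\log^2(2W)\log^4(nW\Delta/\eps))$ time, we can compute a graph that approximates the distances between all pairs of vertices of $S$ within a factor of $1+\eps$. Within the same time, we obtain such approximations from one given vertex to all others. For $W=1$, the time is $\Oh(n\eps^{-3}\log^4(n\Delta/\eps))$.
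\end{corollary}

\section{Conclusion}

We have shown that the distance between two points on a polyhedral surface can be approximated within $1+\eps$ in near-linear time, whatever the genus and the shapes of the faces, and with a polylogarithmic dependence on the weights. Free space axes turn the thin parts of the surface into systems of interval isometries, grid balls cover the rest, and the systems can be compressed without error. Our method does not decide whether exact geodesic shortest paths can be computed in near-linear time. It also leaves open whether the spread can be removed from Corollary~\ref{cor:sssp}, and how far the dependence on $\eps$ can be lowered.

\begin{thebibliography}{99}

\bibitem{aht} I.~Agol, J.~Hass, and W.~Thurston. The computational complexity of knot genus and spanning area. \emph{Trans. Amer. Math. Soc.} 358, 2006.

\bibitem{ams} L.~Aleksandrov, A.~Maheshwari, and J.-R.~Sack. Determining approximate shortest paths on weighted polyhedral surfaces. \emph{J. ACM} 52(1), 2005.

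\bibitem{ch} J.~Chen and Y.~Han. Shortest paths on a polyhedron. In \emph{Proc. 6th Symposium on Computational Geometry}, 1990.

\bibitem{cjv} S.-W.~Cheng, J.~Jin, and A.~Vigneron. Triangulation refinement and approximate shortest paths in weighted regions. In \emph{Proc. 26th ACM-SIAM Symposium on Discrete Algorithms}, 2015.

\bibitem{cnvw} S.-W.~Cheng, H.-S.~Na, A.~Vigneron, and Y.~Wang. Approximate shortest paths in anisotropic regions. \emph{SIAM J. Comput.} 38(3), 2008.

\bibitem{ckv} K.~L.~Clarkson, S.~Kapoor, and P.~M.~Vaidya. Rectilinear shortest paths through polygonal obstacles in $O(n(\log n)^2)$ time. In \emph{Proc. 3rd Symposium on Computational Geometry}, 1987.

\bibitem{dubois} L.~Dubois. Computing the intrinsic Delaunay triangulation of a closed polyhedral surface. arXiv:2601.03954, 2026.

\bibitem{en} J.~Erickson and A.~Nayyeri. Tracing compressed curves in triangulated surfaces. \emph{Discrete Comput. Geom.} 49, 2013.

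\bibitem{gssd} R.~Geisberger, P.~Sanders, D.~Schultes, and D.~Delling. Contraction hierarchies: Faster and simpler hierarchical routing in road networks. In \emph{Proc. 7th Workshop on Experimental Algorithms}, 2008.

\bibitem{ghrw} J.~Gudmundsson, Z.~Huang, A.~van Renssen, and S.~Wong. Spanner for the $0/1/\infty$ weighted region problem. arXiv:2407.01951, 2024.

\bibitem{hp} S.~Har-Peled. Constructing approximate shortest path maps in three dimensions. \emph{SIAM J. Comput.} 28(4), 1999.

\bibitem{ik} R.~Inkulu and S.~Kapoor. A polynomial time algorithm to compute an approximate weighted shortest path. arXiv:1501.00340, 2015.

\bibitem{kapoor} S.~Kapoor. Efficient computation of geodesic shortest paths. In \emph{Proc. 31st ACM Symposium on Theory of Computing}, 1999.

\bibitem{mss} A.~Maheshwari, J.-R.~Sack, and C.~Scheffer. Approximating the integral Fr\'echet distance. arXiv:1512.03359, 2015.

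\bibitem{survey} A.~Maheshwari and S.~Wuhrer. Geodesic paths on 3D surfaces: Survey and open problems. arXiv:0904.2550, 2009.

\bibitem{mm} C.~S.~Mata and J.~S.~B.~Mitchell. A new algorithm for computing shortest paths in weighted planar subdivisions. In \emph{Proc. 13th Symposium on Computational Geometry}, 1997.

\bibitem{mmp} J.~S.~B.~Mitchell, D.~M.~Mount, and C.~H.~Papadimitriou. The discrete geodesic problem. \emph{SIAM J. Comput.} 16(4), 1987.

\bibitem{mp} J.~S.~B.~Mitchell and C.~H.~Papadimitriou. The weighted region problem: Finding shortest paths through a weighted planar subdivision. \emph{J. ACM} 38(1), 1991.

\bibitem{ns} G.~Narasimhan and M.~Smid. \emph{Geometric Spanner Networks}. Cambridge University Press, 2007.

\bibitem{papa} C.~H.~Papadimitriou. An algorithm for shortest-path motion in three dimensions. \emph{Inform. Process. Lett.} 20(5), 1985.

\bibitem{schreiber} Y.~Schreiber. An optimal-time algorithm for shortest paths on realistic polyhedra. \emph{Discrete Comput. Geom.} 43, 2010.

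\bibitem{ss} Y.~Schreiber and M.~Sharir. An optimal-time algorithm for shortest paths on a convex polytope in three dimensions. \emph{Discrete Comput. Geom.} 39, 2008.

\bibitem{sr} Z.~Sun and J.~H.~Reif. On finding approximate optimal paths in weighted regions. \emph{J. Algorithms} 58(1), 2006.

\bibitem{va} K.~R.~Varadarajan and P.~K.~Agarwal. Approximating shortest paths on a nonconvex polyhedron. \emph{SIAM J. Comput.} 30(4):1321--1340. Preliminary version in \emph{Proc. 38th IEEE Symposium on Foundations of Computer Science}, 1997.

\end{thebibliography}

\end{document}
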